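\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mthm}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hyp}{\mathcal H^{hyp}}
\newcommand{\GL}{\mathrm{GL}_2^+\R}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{$\GL$ Orbit Closures in Hyperelliptic Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every orbit closure of rank at least two in a genus zero stratum of quadratic differentials, or equivalently in a hyperelliptic locus of abelian differentials, is a full locus of covers of a genus zero stratum. This was known for strata with at most two zeros. We also show that every Teichm\"uller curve in a hyperelliptic component whose trace field has degree at least three is generated by a cover of one of Veech's regular polygons. The only nonarithmetic Teichm\"uller curves in $\hyp(4)$ are those of the heptagon and the dodecagon.
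\end{abstract}
\maketitle

\section{Introduction}

If $\omega$ is a holomorphic one-form on a hyperelliptic Riemann surface $X$, then $\omega^2$ descends to a quadratic differential $q$ on the sphere with at most simple poles. This identifies the hyperelliptic loci of abelian differentials with the genus zero strata of quadratic differentials. The strata in which $q$ has a single zero give the hyperelliptic components $\hyp(2g-2)$ and $\hyp(g-1,g-1)$.

Apisa \cite{Ap1} proved that every higher rank orbit closure in these components is a branched covering construction. He left open the other hyperelliptic loci, as well as the determination of finitely many exceptional rank one orbit closures in each component. This paper addresses both problems.

Strata are allowed to have marked points. An orbit closure $\M$ in a genus zero stratum is a \emph{full locus of covers} of a genus zero stratum $\cQ'$ if it is the closure of the set of pullbacks $h^*q'$, where $(q',h)$ ranges over a connected component of the following space. The differential $q'$ is any element of $\cQ'$, and $h:\PP^1\to\PP^1$ is a cover branched only over its zeros, poles and marked points. Any marked points upstairs lie over these points. Degree one is allowed.

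\begin{mthm}\label{M1}
In a genus zero stratum of quadratic differentials, with any number of zeros and marked points, every $\GL$ orbit closure of rank at least two is a full locus of covers of a genus zero stratum.
\end{mthm}

So both of Mirzakhani's conjectures on higher rank orbit closures hold in every hyperelliptic locus. The result does not extend to genus one, because of the gothic locus \cite{MMW}.

\begin{cor}
A higher rank orbit closure of a hyperelliptic translation surface has field of definition $\Q$. If the surface is not a translation cover of degree greater than one, then its orbit is dense in its hyperelliptic locus.
\end{cor}
\begin{proof}
The tangent space of a full locus of covers is defined over $\Q$. The pullbacks form an invariant set with nonempty interior in $\M$, so they contain every dense orbit. A cover of spheres lifts to a translation cover of the same degree.
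\end{proof}

We turn to rank one. Let $R_N$ be the curve $y^2=x^N-1$ for $N$ odd, and $y^2=x(x^{N/2}-1)$ for $N$ even, with the form $dx/y$. These are the double regular $N$-gon and the regular $N$-gon with opposite sides identified. They are Veech surfaces with trace field $\Q(\cos 2\pi/N)$ \cite{V}.

\begin{mthm}\label{M2}
Let $(X,\omega)$ be a Veech surface in $\hyp(2g-2)$ or $\hyp(g-1,g-1)$ whose trace field has degree at least three. Then its orbit contains a translation cover of some $R_N$. The only nonarithmetic Teichm\"uller curves in $\hyp(4)$ are those generated by $R_7$ and $R_{12}$.
\end{mthm}

\subsection{Classification of Orbit Closures}
For $g>2$, every orbit in a hyperelliptic component is closed, dense, or contained in a locus of branched covers, and only finitely many closed orbits lie outside the loci of covers \cite{Ap1,Ap2,EFW}. Main Theorem \ref{M2} therefore gives the following.

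\begin{cor}
For $g>2$, an orbit closure in $\hyp(2g-2)$ or $\hyp(g-1,g-1)$ is one of:
\begin{enumerate}
\item the whole component;
\item a locus of branched covers of surfaces of lower genus;
\item the orbit of $R_{2g+1}$, $R_{4g}$ or $R_{4g+2}$;
\item one of finitely many further closed orbits, all with quadratic trace field.
\end{enumerate}
The last case does not occur in $\hyp(4)$.
\end{cor}

\begin{cor}
For $g>2$, the algebraically primitive Teichm\"uller curves in hyperelliptic components are generated by $R_{2g+1}$ and $R_{4g+2}$ when $2g+1$ is prime, and by $R_{4g}$ when $g$ is a power of two.
\end{cor}
\begin{proof}
The cover in Main Theorem \ref{M2} must have degree one, so $N$ is $2g+1$, $4g$ or $4g+2$. It remains to decide when $\Q(\cos2\pi/N)$ has degree $g$, which gives the stated conditions.
\end{proof}

\begin{remark}
These results fall short of a classification of all orbit closures of hyperelliptic surfaces. We expect case (4) never to occur, but prove this only in $\hyp(4)$. We also do not classify rank one orbit closures in genus zero strata with several zeros.
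\end{remark}

\subsection{Relation to Previous Results}
Orbit closures in genus two were classified by McMullen \cite{Mc}, and the non-closed ones in $\hyp(4)$ by Nguyen and Wright \cite{NW}. The closest predecessor of Main Theorem \ref{M1} is the theorem of Apisa \cite{Ap3}, which extends \cite{Ap1} to genus zero strata with at most two zeros. It is suggested there that the conclusion may hold for any number of zeros. Those proofs use cylinder degenerations. Ours does not, and it does not rely on their results.

The closest predecessors of Main Theorem \ref{M2} are due to Lee. He classified the algebraically primitive Teichm\"uller curves in $\hyp(g-1,g-1)$ for $g\ge3$ \cite{Le1}, extending Winsor's result for $g=3$ \cite{Wi}, and in $\hyp(2g-2)$ for $g\ge5$ \cite{Le2}. We replace the hypothesis that the trace field has degree $g$ by degree at least three, and settle the remaining algebraically primitive cases $\hyp(4)$ and $\hyp(6)$.

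Several ideas are borrowed. The filtration of the Hodge bundle by order of vanishing is that of Yu and Zuo \cite{YZ}. It was applied to eigenforms by Bainbridge, Habegger and M\"oller \cite{BHM}, and Lee \cite{Le2} treats the eigenforms at a cusp as orthogonal polynomials. The use of subharmonicity along Teichm\"uller disks follows Filip \cite{Fi2}. Producing all deformations from vector fields with a pole at one point is the idea of Virasoro uniformization \cite{BS}.

\subsection{Organization of the Paper and Remarks on the Proof}
Section \ref{S:back} lists the results that we quote. In Section \ref{S:prim} we represent tangent vectors by Puiseux series in the flat coordinates at the singularities. The Gauss--Manin connection multiplies their leading terms. In Section \ref{S:lead} we determine the algebra formed by the leading terms of vectors tangent to $\M$. In Section \ref{S:cover} we show that the leading terms force symmetries of the full series, and these symmetries produce the covering map. Genus zero enters through the absence of holomorphic one-forms on the sphere.

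Sections \ref{S:eig}--\ref{S:poly} prove Main Theorem \ref{M2} and are independent of Sections \ref{S:prim}--\ref{S:cover}. They study a point of the Teichm\"uller curve at which the Kodaira--Spencer map of a Galois conjugate vanishes. Given two conjugates, we show that the surface at this point covers a regular polygon.

\section{Background}\label{S:back}

An orbit closure $\M$ is an affine invariant submanifold, and its unit area locus carries an ergodic $\mathrm{SL}_2\R$-invariant probability measure of full support \cite{EM,EMM}. As in \cite{Ap1}, we separate its branches along self-intersections. Its tangent space $T$ is a flat subspace of relative cohomology defined over $\R$. Let $p$ be the projection to absolute cohomology. We use three facts.
\begin{itemize}
\item[(A1)] $p(T)$ is symplectic \cite{AEM}, and it is a Hodge substructure \cite{Fi2}. Its dimension is twice the rank of $\M$.
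\item[(A2)] If the absolute class of a holomorphic one-form lies in $p(T)$, then its relative class lies in $T$. This is Filip's splitting theorem \cite{Fi1}.
\item[(A3)] If $\ell$ is the length of the shortest saddle connection, then $1/\ell$ is integrable for the invariant measure \cite{EMa}.
\end{itemize}
For a Teichm\"uller curve we use three more.
\begin{itemize}
\item[(B1)] $H^1$ is an orthogonal sum of flat Hodge substructures, namely the Galois conjugates $L^\sigma$ of the tautological plane $L$ and their complement \cite{Mo1}.
\item[(B2)] The difference of two zeros of $\omega$ is torsion in the factor of the Jacobian corresponding to $\bigoplus L^\sigma$ \cite{Mo2}.
\item[(B3)] At a cusp the surface converges to the nodal surface obtained by making the cylinders infinitely long (see \cite{Mo3}). Flat projections extend to its space of stable differentials. The monodromy of each $L^\sigma$ is a nontrivial unipotent, so its logarithmic Kodaira--Spencer map is nonzero at the cusp \cite{Sch}.
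\end{itemize}

\section{Local Primitives and the Gauss--Manin Connection}\label{S:prim}

This section gives a model for relative cohomology in which the Gauss--Manin connection is explicit.

Let $q$ be a quadratic differential on the sphere and let $(X,\omega)$ be its holonomy double cover. Let $\Sigma=\{z_1,\dots,z_n\}$ be the set of zeros, poles and marked points, and let $q$ have order $m_i-2$ at $z_i$. Thus $m_i\ge1$ and $\sum m_i=2n-4$. The tangent space $H$ to the stratum is the anti-invariant part of the cohomology of $X$ relative to the preimage of $\Sigma$. It has dimension $n-2$.

Choose a point above $z_i$ and let $w$ be the local primitive of $\omega$ vanishing there. Choose a local coordinate $u_i$ on the sphere with $u_i^{m_i}=w^2$. We say that the monomial $wu_i^{-e}=w^{1-2\theta}$ has \emph{degree} $\theta=e/m_i$.

Let $\fh$ be the space of tuples $P=(P_i)$ such that $P_i/w$ is a meromorphic germ at $z_i$, and the derivatives $dP_i/dw$ are the germs of one rational function $P_w$ with no poles outside $\Sigma$. The degree of $P$ is the largest degree of a term of some $P_i$. We write $\fh_{\le\theta}$ and $\fh_{<\theta}$ for the resulting subspaces. For $P\in\fh_{\le\theta}$, the \emph{leading vector} $\sigma_\theta(P)$ lists the coefficients of degree $\theta$. It lies in $\C^{I_\theta}\subset\C^n$, where $I_\theta=\{i:\theta m_i\in\Z\}$.

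Extend $P$ by anti-invariance to all points above $\Sigma$. Its components are local primitives of the form $P_w\omega$. Continuing the primitive at the start of a path and subtracting the primitive at its end gives a number, and this defines a class $[P]\in H$. The class vanishes exactly when the $P_i$ are the germs of a single anti-invariant meromorphic function on $X$. The tuple $w$ represents $[\omega]$.

\begin{lem}\label{L:model}
\begin{enumerate}
\item The finitely many terms of positive degree of $P\in\fh$ may be prescribed arbitrarily. They determine $P$ up to a multiple of $w$.
\item $\fh_{<1/2}=H^{1,0}$ and $\fh_{\le1/2}=H^{1,0}\oplus\ker p$.
\item Up to a constant, the cup product of $p[P]$ and $p[Q]$ is $\sum\operatorname{Res}_{z_i}P_i\,dQ_i$. It vanishes if the degrees add up to less than one. If they are $1-\theta$ and $\theta$, it is
\[\Big(\frac12-\theta\Big)\sum_i m_i\,\sigma_{1-\theta}(P)_i\,\sigma_\theta(Q)_i .\]
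\item $\fh_{<1}$ maps isomorphically onto the hyperplane of $H$ orthogonal to $\omega$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the partial fraction decomposition of $P_w$. The terms of degree $1/2$ are constants of integration, which gives (2). Part (3) is the bilinear relation. If $P\in\fh_{<1}$ is a meromorphic function on $X$, then $P\omega$ descends to a holomorphic one-form on the sphere, so $P=0$. Hence $\fh_{<1}$ injects into $H$. It is orthogonal to $\omega$ by (3), and has dimension $1+\sum(m_i-1)=n-3$ by (1).
\end{proof}

Now let $q$ and $P$ vary holomorphically in a family. Suppose that $C\in\fh$ represents the derivative of $[\omega]$ along a tangent vector. Write $\partial_C$ for differentiation of the coefficients of a series along this vector.

\begin{lem}[Product Lemma]\label{L:prod}
The tuple
\[\nabla_CP=\big(\partial_CP_i+C_i\,dP_i/dw\big)_i\]
lies in $\fh$ and represents the Gauss--Manin derivative of $[P]$. If $C$ and $P$ have degrees at most $\theta>0$ and $\theta'$, then $\nabla_CP$ has degree at most $\theta+\theta'$. Its leading vector is the coordinatewise product $(1-2\theta')\sigma_\theta(C)\sigma_{\theta'}(P)$.
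\end{lem}
\begin{proof}
Let $s$ be a parameter in the given direction. Continue $w$ and $C$ to multivalued functions on the complement of the singularities. A change of branch, or of the starting singularity, adds a relative period $\varpi(s)$ to $w$ and adds $\varpi'(s)$ to $C$. So the vector field $\partial_s|_w+C\partial_w$ is single-valued. Apply it to the multivalued function $P$. The branches of $P$ differ by the periods of $[P]$, so the branches of the result differ by their derivatives. The statement about degrees is read off from the formula.
\end{proof}

\section{The Leading Terms of Tangent Vectors}\label{S:lead}

In this section and the next, $\M$ is an orbit closure of rank at least two in a genus zero stratum. Let $\ft\subset\fh$ be the preimage of $T$. Since $T$ is flat, $\nabla_CP$ is a section of $\ft$ whenever $C$ and $P$ are. For $0<\theta<1$ put $\fa_\theta=\sigma_\theta(\ft_{\le\theta})$. Our goal is to describe these spaces.

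By (A1) and (A2), there is an orthogonal decomposition $H^{1,0}=V\oplus V'$ into holomorphic subbundles. Here $V=H^{1,0}\cap T$, and $V'$ is orthogonal to $p(T)$. Let $\pi$ be the projection onto $V$.

\begin{prop}\label{P:filt}
For $0<\theta<1/2$, the projection $\pi$ preserves $\fh_{\le\theta}$. The induced projection of $\C^{I_\theta}$ is locally constant on $\M$.
\end{prop}
\begin{proof}
Since $\pi\omega=\omega$, we may assume by induction that $\pi$ preserves $\fh_{<\theta}$. Let $\theta'\in[\theta,1/2)$ be minimal such that $\pi\fh_{\le\theta}\subset\fh_{\le\theta'}$ throughout $\M$. Then $\pi$ induces a matrix $\Phi:\C^{I_\theta}\to\C^{I_{\theta'}}$, which is locally holomorphic on $\M$. Relabeling the $z_i$ or changing the $u_i$ alters $\Phi$ by unitary matrices. So the Hilbert--Schmidt norm $\|\Phi\|$ is well defined. The function
\[F=\|\Phi\|\cdot\mathrm{Area}^{\theta-\theta'}\]
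is invariant under multiplication of $\omega$ by complex scalars.

We claim that $F\le C/\ell$ on the unit area locus. Fix $i\in I_\theta$. The coordinate $u_i$ is univalent on the disk $|u_i|<\rho=(\ell/2)^{2/m_i}$. Choose a global coordinate $x=u_i^{-1}+O(u_i)$ on the sphere. A univalent function $1/u+O(u)$ on the unit disk omits only values of modulus at most $2$. Hence $|x|\le2/\rho$ outside our disk, and $|x|\le2/|u_i|$ inside it.

The holomorphic form $x^{\theta m_i}\omega$ therefore has $L^2$ norm at most $C\ell^{-2\theta}$. Its leading vector is $(1-2\theta)^{-1}$ times the $i$th basis vector. The projection $\pi$ does not increase norms. Finally, integration over a flat disk of radius $\ell/2$ shows that the coefficients of degree $\theta'$ of a holomorphic form are at most $C\ell^{2\theta'-1}$ times its norm. So $F\le C\ell^{2\theta'-2\theta-1}$, which proves the claim. By (A3), $F$ is integrable.

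Parametrize a Teichm\"uller disk holomorphically by $\operatorname{Re}\omega+\tau\operatorname{Im}\omega$. The area is proportional to $\operatorname{Im}\tau$, so where $F>0$ we have
\[\Delta\log F\ge(\theta'-\theta)/(\operatorname{Im}\tau)^2 .\]
Thus $F$ is subharmonic, and it is at most its average over any hyperbolic circle about a given point. By invariance of the measure, the two sides of this inequality have the same integral. They are continuous, so $F$ is harmonic on every disk.

Now $\Delta F=F(\Delta\log F+|\nabla\log F|^2)$. If $\theta'>\theta$, this forces $F=0$, contrary to the choice of $\theta'$. So $\theta'=\theta$, and $F$ is constant on disks. By ergodicity it is constant on $\M$. A holomorphic matrix of constant norm is locally constant.
\end{proof}

\begin{prop}\label{P:dual}
The spaces $\fa_\theta$ are locally constant. For $\theta\ne1/2$, the form $\sum m_ib_ic_i$ is a perfect pairing between $\fa_\theta$ and $\fa_{1-\theta}$. If $\theta+\theta'<1$, then $\fa_\theta\cdot\fa_{\theta'}\subset\fa_{\theta+\theta'}$.
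\end{prop}
\begin{proof}
For $\theta<1/2$, Proposition \ref{P:filt} gives a constant splitting $\C^{I_\theta}=\fa_\theta\oplus\fa'_\theta$, where $\fa'_\theta$ consists of leading vectors of elements of $V'$. By Lemma \ref{L:model}(3), $\fa_{1-\theta}$ annihilates $\fa_\theta'$. Hence $\dim\fa_{1-\theta}\le\dim\fa_\theta$.

By (A2), $\ft_{\le1/2}=V\oplus(T\cap\ker p)$. So $\fa_{1/2}$ is constant. Since $\bar\omega\in T$, Lemma \ref{L:model}(4) gives $\dim\ft_{<1}=\dim T-1$. Therefore
\[\sum_{\theta>1/2}\dim\fa_\theta=\operatorname{rank}\M-1=\sum_{\theta<1/2}\dim\fa_\theta .\]
It follows that $\fa_{1-\theta}$ is the whole annihilator of $\fa'_\theta$, which proves the first two claims. The third follows from the Product Lemma, since at least one of $\theta,\theta'$ differs from $1/2$.
\end{proof}

\begin{lem}[Block Lemma]\label{L:block}
There are an integer $\mu\ge3$ and a vector $c\in\fa_{1/\mu}$, with support $S$, having the following properties.
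\begin{enumerate}
\item $\fa_\theta=0$ unless $1/\mu\le\theta\le1-1/\mu$.
\item $\sum m_ic_i^\mu\ne0$.
\item If $b\in\fa_\theta$ and $b|_S\neq0$, then $\theta=k/\mu$ for an integer $k$, and $b|_S$ is a multiple of $c^k$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\theta_0$ be minimal with $\fa_{\theta_0}\ne0$. Since the rank is at least two, $\theta_0<1/2$. By duality, $\fa_\theta=0$ for $\theta>1-\theta_0$. Powers of a nonzero vector are nonzero, so $\fa_{k\theta_0}\ne0$ whenever $k\theta_0<1$. The largest such $k$ must then satisfy $k\theta_0=1-\theta_0$. Thus $\theta_0=1/\mu$ with $\mu\ge3$, and (1) holds.

Choose $b\in\fa_{\theta_0}$ with maximal support. Multiplication by $b^{\mu-2}$ is an injection $\fa_{\theta_0}\to\fa_{1-\theta_0}$, hence a bijection. So for $b',b''\in\fa_{\theta_0}$ we have $b'b''b^{\mu-3}\in b^{\mu-2}\fa_{\theta_0}$. This says that $b^{-1}\fa_{\theta_0}$ is a unital algebra of functions on the support of $b$. It is therefore spanned by the indicator functions of a partition.

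Hence $\fa_{\theta_0}$ has a basis of vectors with disjoint supports, and their $(\mu-1)$st powers form a basis of $\fa_{1-\theta_0}$. Let $c$ be one of these vectors. Then (2) follows from duality. For (3), multiply the given vector by $c$ as often as the degree stays below one. The result is nonzero and supported on $S$. By (1) it lies in $\fa_{1-\theta_0}$, so it is a multiple of $c^{\mu-1}$.
\end{proof}

\section{Higher Rank Orbit Closures are Loci of Covers}\label{S:cover}

We now prove Main Theorem \ref{M1}. Work on a small open subset of $\M$, which we shrink as needed, and put $\lambda_k=1-2k/\mu$. By the Block Lemma, $\ft_{<1}$ has a holomorphic frame, adapted to the filtration by degree, consisting of:
\begin{itemize}
\item the tuple $w$;
\item sections $P^k$ of degree $k/\mu$ with leading vector $c^k$, for $1\le k<\mu$;
\item further sections $Q$ whose leading vectors vanish on $S$.
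\end{itemize}

Let $i\in S$, and let $\epsilon$ be any solution of $\epsilon^{m_i/\mu}=c_i$. For $P\in\fh$, substitute $\epsilon w^{2/m_i}$ for $u_i$ in $P_i/w$ and multiply back by $w$. We call the resulting Puiseux series in $w$ a \emph{normalized expansion} of $P$. Since $\epsilon$ is constant, the formula of the Product Lemma holds for normalized expansions. Every normalized expansion of $P^k$ has leading coefficient one.

\begin{lem}[Rigidity Lemma]\label{L:rigid}
All normalized expansions of an element of $\ft_{<1}$ coincide. In particular, they contain only terms with degree in $\frac1\mu\Z$.
\end{lem}
\begin{proof}
Fix two choices of $(i,\epsilon)$ and let $\Delta P$ be the difference of the two expansions of $P$. For a frame element $P$ of degree $\theta$, the series $\Delta P$ has degree less than $\theta$. Suppose that these series are not all zero, and let $\delta>0$ be the smallest drop in degree that occurs. Let $d(P)$ be the coefficient of $\Delta P$ in degree $\theta-\delta$, and write $d_k=d(P^k)$. We will use the following consequence of the choice of $\delta$:
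\begin{equation}\label{E:drop}
\text{if $\theta\le1$ and $P\in\ft_{<\theta}$, then $\Delta P$ has no term of degree $\theta-\delta$.}
\end{equation}

Let $Q$ be one of the further frame elements, of degree $\theta$. Then $\theta+1/\mu\le1$, and $\nabla_QP^1$ has degree less than $\theta+1/\mu$. The coefficient of $\Delta\nabla_QP^1$ in degree $\theta+1/\mu-\delta$ is $\lambda_1d(Q)$. So $d(Q)=0$.

Next, $\nabla_{P^j}P^k$ has leading vector $\lambda_kc^{j+k}$. The coefficient of $\Delta\nabla_{P^j}P^k$ in degree $(j+k)/\mu-\delta$ is $\lambda_kd_j+(\lambda_k+2\delta)d_k$. Applying \eqref{E:drop} to $\nabla_{P^j}P^1-\lambda_1P^{j+1}$ gives
\begin{equation}\label{E:rec}
\lambda_1d_{j+1}=\lambda_1d_j+(\lambda_1+2\delta)d_1\qquad(1\le j\le\mu-2).
\end{equation}
The section
\begin{equation}\label{E:comm}
R=\lambda_1\nabla_{P^1}P^2-\lambda_2\nabla_{P^2}P^1
\end{equation}
has degree less than $3/\mu\le1$. Applying \eqref{E:drop} to it gives $2\delta(\lambda_1d_2-\lambda_2d_1)=0$. Combine this with \eqref{E:rec} for $j=1$. Since $2\lambda_1-\lambda_2=1$, we obtain $(1+2\delta)d_1=0$. By \eqref{E:rec} every $d_k$ vanishes, contrary to the choice of $\delta$.

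For the last statement, compare the different choices of $\epsilon$ at one point of $S$.
\end{proof}

\begin{lem}\label{L:poles}
The rational function $h=P^1_w$ has no poles outside $S$.
\end{lem}
\begin{proof}
Suppose that the largest degree $\theta$ of a term of $P^1$ outside $S$ is positive. Then $\theta<1/\mu$. Let $b\ne0$ be the vector of coefficients of degree $\theta$ outside $S$. We may take $P^2=\lambda_1^{-1}\nabla_{P^1}P^1$. Outside $S$, the section $R$ in \eqref{E:comm} then has degree $3\theta$ and leading vector
\[\frac{1-2\theta}{\lambda_1}\big(\lambda_1(1-4\theta)-\lambda_2(1-2\theta)\big)b^3=\frac{2(1-2\theta)}{\lambda_1}\Big(\frac1\mu-\theta\Big)b^3\neq0 .\]
By the Rigidity Lemma, we can subtract multiples of $P^2$ and $P^1$ to remove all terms of positive degree on $S$. This does not affect the terms of degree $3\theta$ outside $S$. Call the result $R_3$.

Suppose that $R_k\in\ft$ has no terms of positive degree on $S$, that it has degree $k\theta$, and that its leading vector is a nonzero multiple of $b^k$. If $(k+1)\theta<1$, then subtracting a multiple of $P^1$ from $\nabla_{R_k}P^1$ gives $R_{k+1}$ with the same properties. So $\fa_{k\theta}\ne0$ for the largest $k$ with $k\theta<1$. But then $k\theta\ge1-\theta>1-1/\mu$, contrary to the Block Lemma.
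\end{proof}

\begin{lem}\label{L:cover}
There is a quadratic differential $q'$ on the sphere, with a zero of order $\mu-2$ at $\infty$, such that $q=h^*q'$.
\end{lem}
\begin{proof}
For $i\in S$ put $v=u_i^{m_i/\mu}/c_i$. By the Rigidity Lemma, $h$ is a Laurent series $\lambda_1/v+\cdots$ in $v$ that does not depend on $i$. Also $q=\frac{\mu^2}4c_i^\mu v^{\mu-2}dv^2$. Hence there is one meromorphic germ $G$ at $\infty$ such that
\[q/dh^2=c_i^\mu\,G(h)\quad\text{near }z_i,\text{ for every }i\in S .\]
By Lemma \ref{L:poles}, $S$ is the entire fiber $h^{-1}(\infty)$. So the trace under $h$ of the rational function $q/dh^2$ equals $\frac1\mu\big(\sum m_ic_i^\mu\big)G$ near $\infty$. The constant is nonzero by the Block Lemma, so $G$ is rational. The displayed identity, for any one $i$, now holds on the whole sphere.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{M1}]
The differential $q'$ has finite area. Let $\Sigma'$ consist of its zeros and poles, the set $h(\Sigma)$, and the critical values of $h$. After shrinking our open set, the marked differential $(q',\Sigma')$ varies holomorphically in a fixed stratum $\cQ'$, and $h$ has constant topological type. Use primes for the objects attached to $q'$. The map $h$ lifts to a translation cover $X\to X'$, and $T\subset h^*H'$.

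The map $h^*:H'\to H$ is injective. Indeed, a class in its kernel has no absolute periods, so it is given by anti-invariant constants at the points above $\Sigma'$. These constants vanish above $h(\Sigma)$. The other points of $\Sigma'$ are simple poles of $q'$, and the constants vanish there by anti-invariance.

We claim that $T=h^*H'$. Let $\fh'_\infty\subset\fh'$ consist of the tuples with no terms of positive degree except at $\infty$. This space surjects onto $H'$. To see this, let $x$ be the affine coordinate on the target. The unwanted terms of any tuple can be removed by subtracting $\omega'/dx$ times a rational function of $x$ with poles in $\Sigma'$.

Let $E_1\in\fh'_\infty$ represent the holomorphic form $x\omega'$, so that $h^*E_1=P^1$. Suppose that $E_k\in\fh'_\infty$ has degree exactly $k/\mu$ and that $h^*E_k\in\ft$. By injectivity, the derivative of $[\omega']$ along the tangent vector $[h^*E_k]$ is $[E_k]$. So we may define $E_{k+1}=\nabla_{E_k}E_1$. It lies in $\fh'_\infty$, and it has degree exactly $(k+1)/\mu$ because $\lambda_1\ne0$. Moreover, $h^*E_{k+1}=\nabla_{h^*E_k}P^1\in\ft$. By Lemma \ref{L:model}(1), the $E_k$ and $w$ span $\fh'_\infty$. This proves the claim.

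Thus an open subset of $\M$ coincides with the set of pullbacks from an open subset of a connected space of covers of $\cQ'$. All pullbacks from this space lie in $\M$, by analytic continuation. They form an invariant set with nonempty interior, so they are dense in $\M$.
\end{proof}

\section{Eigenforms on Teichm\"uller Curves}\label{S:eig}

From now on, $(X,\omega)$ is a Veech surface in a hyperelliptic component, and the notation of Sections \ref{S:prim}--\ref{S:cover} is no longer in force. Put $m=2g-1$ in $\hyp(2g-2)$, and $m=2g$ in $\hyp(g-1,g-1)$. The goal of this section is a set of differential identities for a conjugate eigenform.

Write the surface $\operatorname{Re}\omega+\tau\operatorname{Im}\omega$ as
\[y^2=f(x,\tau),\qquad\omega=dx/y,\]
where $f$ is monic of degree $m+2$ and its roots sum to zero. The coordinate $x$ is unique up to an $m$th root of unity. An element of the Veech group with automorphy factor $c\tau+d$ multiplies $x$ by an $m$th root of $(c\tau+d)^2$. At a cusp, (B3) shows that $f$ converges to the equation of a nodal curve, whose stable differentials have basis $x^j\omega$, $0\le j<g$.

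We say that a function has \emph{weight} $j$ if its $m$th power is a holomorphic modular form of weight $2j$ for the Veech group. Functions of negative weight vanish, and those of weight zero are constant. A function of positive weight has a zero, possibly at a cusp.

Let $\mathcal R$ be the ring of polynomials in $x$ with coefficients locally holomorphic in $\tau$. A dot denotes $\partial_\tau$ at fixed $x$. Estimates $O(x^j)$ refer to $x=\infty$. For a Laurent series there, $(\cdot)_+$ is its polynomial part and $(\cdot)_-$ is the rest. Let $w$ be the primitive of $\omega$ vanishing at a point at infinity, so that $\partial_w=y\partial_x$.

Let $v\in\mathcal R$ be the polynomial of degree at most $m+1$ with $v(z)=\dot z$ at each root $z(\tau)$ of $f$. The vector field $D=\partial_\tau+v\partial_x$ is tangent to the Weierstrass sections, and it preserves $\mathcal R$ and $y\mathcal R$. Put
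\[Dw=yS,\qquad\eta=(yS)_w\in\mathcal R,\qquad\zeta=(vS-fS^2/2)_- .\]
Then $S=O(1/x)$ and $v=fS+O(1)$. So the derivative $\partial=D-yS\partial_w$ at fixed $w$ preserves each estimate $O(x^j)$.

The cohomology of the affine curve is $\mathcal R\omega/d(y\mathcal R)$, and polynomials of degree at most $m$ inject into it. Its connection is $\nabla[p\omega]=[(Dp+\eta p)\omega]$. A primitive of a polynomial form lies in $y\mathcal R$ if it has no periods and vanishes at a Weierstrass point. All relative periods of $\omega$ are linear in $\tau$, so $D^2w\in y\mathcal R$. Since $D^2w=y\big(\dot S+(vS-fS^2/2)_x\big)$, this gives
\begin{equation}\label{E:geo}
\dot S+\zeta_x=0 .
\end{equation}

Let $\xi(p)$ be the coefficient of $1/x$ in $pS$, which is a residue of $(Dw)\,p\,\omega$. Since $\eta\in\mathcal R$ and $D^2w\in y\mathcal R$, the functional $\xi$ kills exact forms and satisfies $\frac d{d\tau}\xi(p)=\xi(Dp+\eta p)$. That is, $\xi$ is flat. If $p,p'$ have degree less than $g$, the residue formula for the cup product shows that $\langle\nabla[p\omega],[p'\omega]\rangle$ is a fixed nonzero multiple of $\xi(pp')$. In particular, $\xi(1)$ is a nonzero constant. We rescale $\tau$ by a complex constant so that $\xi(1)=1$.

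\begin{lem}\label{L:eig}
Let $L'$ be a flat Hodge substructure of rank two orthogonal to $L$. Then $(L')^{1,0}$ is spanned by $a\omega$, where $a$ is monic of a fixed degree $e$ with $0<e<m/2$, including at the cusps. Moreover, $(aS)_-=O(x^{-e-1})$. Orthogonal substructures have different degrees.
\end{lem}
\begin{proof}
In the basis $x^j\omega$, the $(i,j)$ entry of the projection $\pi$ onto $L'$ has weight $j-i$. So $\pi$ is triangular with constant diagonal. It is a projection of rank one, so exactly one diagonal entry is nonzero, say the $e$th. Take $a\omega=\pi(x^e\omega)$. For $j<e$ we have $\pi(x^j\omega)=0$, and hence $\xi(ax^j)=0$. The product of the projections onto two orthogonal substructures is zero, so their degrees differ. In particular $e\ne0$.
\end{proof}

The function $\chi=\xi(a^2)$ has weight $2e$ and is the Kodaira--Spencer map of $L'$. Call $L'$ \emph{admissible} if $\chi\not\equiv0$ and the integral of $a\omega$ from infinity to a Weierstrass point is a fixed rational combination of its periods. The second condition is automatic for $m$ odd. By (B2) and (B3), each conjugate $L^\sigma\ne L$ is admissible, and its function $\chi$ is nonzero at the cusps.

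Put $H=a/\sqrt\chi$. Since $\langle\nabla[H\omega],[H\omega]\rangle$ is constant, we have
\[\nabla^2[H\omega]=-V[H\omega]\]
for a meromorphic function $V(\tau)$. Put $\varphi=(aS)_+$ and $u=\varphi/a$.

\begin{prop}\label{P:int}
Suppose that $L'$ is admissible.
\begin{enumerate}
\item The residues of $u\,dx$ do not depend on $\tau$.
\item There are constants $c_j$ such that
\[S=u+\partial_x\sum_{2e\le j<m}c_jH^{-j/e}+O(x^{-m-1}).\]
If $\chi$ has a zero of order $\nu$, then $c_j=0$ unless $2e$ divides $\nu j$.
\item There is $K\in\mathcal R$ with $2K\equiv f\varphi^2\pmod a$ and $K\equiv-\dot\chi/2e\pmod\chi$ such that
\[\dot u+(vu-fu^2/2+K/a^2)_x\in\mathcal R .\]
\item Modulo $\chi$, the polynomial $Da+\eta a-(y\varphi)_w$ is a multiple of $a$ by a function of $\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $A$ be the primitive of $H\omega$ vanishing at infinity. By admissibility, $D^2A+VA\in y\mathcal R$. Writing $D=\partial+yS\partial_w$ gives
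\[D^2A=\partial^2A+H\,D^2w+2y\big(S\dot H+(vS-fS^2/2)H_x\big).\]
Since $\partial^2A+VA=O(x^{e-m/2})$, we obtain $(S\dot H+\zeta H_x)_-=O(x^{e-m-1})$. By \eqref{E:geo}, this says that
\begin{equation}\label{E:par}
\partial_\tau(HS)_-+\partial_x(H\zeta)_-=O(x^{e-m-1}).
\end{equation}
By Lemma \ref{L:eig}, it follows that $(H\zeta)_-=O(x^{-e})$.

Put $\psi=(a\zeta)_+$. Then $S^\flat=S-u=\chi x^{-2e-1}+\cdots$ and $\zeta^\flat=\zeta-\psi/a=O(x^{-2e})$. By \eqref{E:geo}, the function $\dot u+(\psi/a)_x$ is $O(x^{-2e-1})$. It has denominator $a^2$, so it vanishes. This proves (1), and also shows that $\dot S^\flat+\zeta^\flat_x=0$.

Now \eqref{E:par} becomes $S^\flat\dot H+\zeta^\flat H_x=O(x^{e-m-1})$. Hence the $\tau$-derivative of $\int_\infty S^\flat dx$ at fixed $H$ is $O(x^{-m})$. This gives the expansion in (2). The coefficient of $a^{-j/e}$ in this integral is $c_j\chi^{j/2e}$, and it is single-valued and holomorphic in $\tau$. The rest of (2) follows. We also see that $S^\flat\equiv O(x^{-m-1})$ modulo $\chi$.

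Put $Q_0=(vS-fS^2/2)_+$ and $K=a^2(Q_0+\psi/a-vu+fu^2/2)$. Then $K$ is a polynomial that satisfies the first congruence and the differential equation in (3). Substituting $S=u+S^\flat$ gives
\[K=a^2\big(f(S^\flat)^2/2+S^\flat(v-fS)-\zeta^\flat\big).\]
The first term is $O(x^{2e-m})$ modulo $\chi$, and the second is $O(1/x)$. The third is $-\dot\chi/2e+O(1/x)$. Taking polynomial parts proves (3).

The polynomial in (4) represents $\nabla[a\omega]$. It is the $w$-derivative of $\partial\int_\infty a\omega+y(aS)_-$, so it has degree at most $m-e$. Since $\nabla[a\omega]$ is proportional to $[a\omega]$ modulo $\chi$, part (4) follows.
\end{proof}

\section{Zeros of the Kodaira--Spencer Map}\label{S:zero}

This section describes an admissible eigenform near a zero of $\chi$. Translate $\tau$ so that the zero is at $\tau=0$, and let $\nu$ be its order. With $t=z+1/z$, define the Chebyshev polynomials and the function $\sigma$ by
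\[T_j(t)=z^j+z^{-j},\qquad U_j(t)=\frac{z^{j+1}-z^{-j-1}}{z-z^{-1}},\qquad\sigma(t)=1/z\quad(|z|>1).\]
Thus $\sigma^2=t\sigma-1$. The function $\sigma$ is the Cauchy transform of the semicircle probability measure $\varrho$ on $[-2,2]$, for which the $U_j$ are orthonormal.

Let $P$ be a zero of $a$, of multiplicity $s$, on the affine curve $X_0$ at $\tau=0$. Near $P$, we let $w$ denote a branch of the primitive, shifted by a constant so that it vanishes at $P$ when $\tau=0$. Put $W=yu$.

\begin{lem}[Local Model Lemma]\label{L:local}
At $\tau=0$, the function $W$ has a pole at $P$ of some order $d\ge1$, and
\[2s=(d+1)\nu+d-1 .\]
Suppose that $d=1$. Let $\kappa$ be the residue of $u\,dx$ at $P$, and put $\lambda^2=-\kappa\tau$ and $t=w/\lambda$. As $\tau\to0$ with $t$ bounded,
\[H^2\to\frac\nu{e\kappa}U_\nu(t)^2,\qquad u\,dx\to\kappa\frac{U_{\nu-1}(t)}{U_\nu(t)}dt .\]
\end{lem}
\begin{proof}
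In the coordinates $(w,\tau)$, write $D=\partial_\tau+N\partial_w$ with $N$ holomorphic. Put $F=aW=y\varphi$. By Proposition \ref{P:int}, $K$ is $\tau^{\nu-1}$ times a unit, $F^2=2K$ at the zeros of $a$, and
\begin{gather}
W_\tau+(NW-W^2/2+K/a^2)_w\ \text{ is holomorphic},\label{E:burg}\\
a_\tau+(Na-F)_w\in(a,\tau^\nu).\label{E:iso}
\end{gather}

Expand $W=\sum W_j(w)\tau^j$. Since $F\neq0$ at the zeros of $a$ for $\tau\ne0$, some $W_j$ has a pole at $P$. Take the least such $j$. The pole has order at most $s$, because $aW$ is holomorphic. If $0<j<\nu$, the coefficient of $\tau^{j-1}$ in \eqref{E:burg} has a pole. If $j\ge\nu$, the coefficient of $\tau^{\nu-1}$ has a pole of order $2s+1$. So $j=0$ and $1\le d\le s$.

For $\rho>0$, let $\ord$ be the valuation with $\ord\tau=1$ and $\ord w=\rho$. A bar denotes the corresponding initial form. Take the largest $\rho\le1/(d+1)$ for which $\ord a=s\rho$ and $\ord F=(s-d)\rho$. Then $\ord W=-d\rho$. The zeros of $a$ near $P$ are $O(\tau^\rho)$, and evaluating $F^2=2K$ at one of them gives
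\begin{equation}\label{E:ineq}
\nu-1\ge2(s-d)\rho .
\end{equation}

Suppose that $\rho<1/(d+1)$. Then \eqref{E:burg} and \eqref{E:ineq} give $\ord W_\tau\ge-(2d+1)\rho>\ord W-1$. Similarly, \eqref{E:iso} gives $\ord a_\tau\ge\min((s-d-1)\rho,\nu)>\ord a-1$. So $\bar W$ and $\bar a$ do not involve $\tau$. Hence $\bar a$ and $\bar F$ are monomials in $w$, and $\rho$ could be increased. This contradiction shows that $\rho=1/(d+1)$.

If \eqref{E:ineq} were strict, the initial form of \eqref{E:burg} would be $\bar W_\tau=\bar W\bar W_w$. But $\bar W$ is a nonzero rational function of $w$ vanishing at infinity, and this equation fails at a pole. So \eqref{E:ineq} is an equality, which is the stated formula.

Now let $d=1$, so that $s=\nu$. The initial form of \eqref{E:burg} gives $\bar W_\tau=\bar W\bar W_w+O(w^{-2\nu-1})$ as $w\to\infty$. This determines the first $\nu$ terms of $\bar W=\kappa/w+\cdots$, which is a series in the monomials $\tau^jw^{-2j-1}$. They agree with those of the exact solution $(\kappa/\lambda)\sigma(t)$. Since $U_{\nu-1}/U_\nu=\sigma+O(t^{-2\nu-1})$, uniqueness of Pad\'e approximants gives
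\[\bar a=c\lambda^\nu U_\nu(t),\qquad\bar F=c\kappa\lambda^{\nu-1}U_{\nu-1}(t)\]
for a constant $c$. At the roots of $U_\nu$ we have $U_{\nu-1}^2=1$. There $F^2=2K\sim-\nu\chi/(e\tau)$, so $c^2\lambda^{2\nu}/\chi\to\nu/(e\kappa)$.
\end{proof}

\section{Two Conjugates Force a Regular Polygon}\label{S:poly}

Main Theorem \ref{M2} will follow from the next result.

\begin{thm}\label{T:two}
Suppose that there are two orthogonal admissible substructures whose functions $\chi_1,\chi_2$ are nonzero at the cusps. Then, up to scale, the surface at a zero of $\chi_1$ covers $R_N$ for some $N\ge7$.
\end{thm}

We use subscripts for the two substructures, with $e_1<e_2$. The function $\chi_1$ has positive weight, so it has a zero in the disk. We place it at $\tau=0$ and work on a slit neighborhood of this point. Let $\nu_i$ be the order of $\chi_i$ at $0$. Put $r=2$ if $\nu_1$ and $\nu_2$ are both even, and $r=1$ otherwise. Write $U_{\nu_i}(t)=\Pi_i(t^r)$.

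\begin{lem}[Common Parameter Lemma]\label{L:common}
The ratio $k=e_i/\nu_i$ is the same for $i=1,2$. On $X_0$, the functions $a_1$ and $a_2$ vanish at the same $2k$ points $P$, and at each of them $d=1$ and $\kappa=1/k$. For suitable signs of $\sqrt{\chi_i}$, there is a polynomial $Z$ in $x$, of degree $rk$, with $H_i=\Pi_i(Z)$. With $\lambda^2=-\tau/k$, the polynomial $\lambda^rZ$ is holomorphic at $\tau=0$, where it equals $(\pm w)^r+\cdots$ near each $P$.
\end{lem}
\begin{proof}
At any zero of $\chi_1$ we have $S=u_1+O(x^{-m-1})$. So the polynomial $a_1a_2(u_1-u_2)$ is $O(1/x)$, and it vanishes. Hence $u_1=u_2$ there, and $\chi_2=0$. By the Local Model Lemma, $a_1$ and $a_2$ have the same zeros, with the same values of $d$. Summing over these zeros gives
\[4e_i=\nu_i\sum(d+1)+\sum(d-1).\]
Thus $\nu_2/e_2\ge\nu_1/e_1$, with equality only if every $d$ is one. So $\chi_2^{e_1}/\chi_1^{e_2}$ has no poles. It has weight zero and is therefore a nonzero constant. We conclude that $\chi_1$ and $\chi_2$ have the same zeros, and that equality holds at each of them.

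Fix $c\in\C$, and consider the symmetric functions of the values of $H_2^2$ at the $2e_1$ roots of $H_1^2=c$. They are invariant under the Veech group and bounded at the cusps. They are also bounded near the zeros of $\chi_1$, since the Local Model Lemma accounts for all of these roots with $t$ bounded. So they are constant. Consequently the image of $x\mapsto(H_1,H_2)$ is a plane curve $\mathcal C$ that does not depend on $\tau$.

At each $P$, the Local Model Lemma gives a parametrization
\[t\mapsto(k\kappa)^{-1/2}\big(\pm U_{\nu_1}(t),\pm U_{\nu_2}(t)\big)\]
of $\mathcal C$. The values of $H_1^2$ on $\mathcal C\cap\{H_2=0\}$ are therefore $1/(k\kappa)$ times a fixed finite set of nonnegative numbers, not all zero. So $\kappa$ does not depend on $P$. The $2k$ residues add up to $2\xi(1)=2$, so $\kappa=1/k$.

Suppose that $\tilde t=\epsilon t+O(1)$ is a germ at infinity with $U_{\nu_i}(\tilde t)^2=U_{\nu_i}(t)^2$ for both $i$. We have $U_\nu=z^\nu(1+z^{-2}+O(z^{-4}))$. Taking the ratio of the two equations gives $\tilde z=\epsilon z(1+O(z^{-4}))$. Either equation then gives $\epsilon^2=1$, and so $\tilde t=\pm t$.

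It follows that $t^r$ is a coordinate on the normalization of $\mathcal C$, and that the parametrizations at the different points $P$ agree up to $t\mapsto\pm t$. Let $Z$ be the pullback of this coordinate. Since $H_1=\Pi_1(Z)$, the polynomial $Z$ equals $(H_1^{r/\nu_1})_+$ plus a constant, and the constant is zero if $r=1$. As $\lambda^{\nu_1}H_1$ is holomorphic at $\tau=0$, so is $\lambda^rZ$.
\end{proof}

From now on $t=Z^{1/r}$. Note that $m>2e_2\ge4rk$. Let
\[\cL_0=(t^2-4)\partial_t^2+3t\partial_t,\]
so that $\cL_0U_j=j(j+2)U_j$. This operator preserves polynomials in $Z$.

\begin{lem}[Wave Equation Lemma]\label{L:wave}
Near each $P$, the function $\lambda t$ is holomorphic at $\tau=0$ and is a local coordinate. Put $Y=\partial w/\partial t$ and $G=Dt$. There is a meromorphic function $B(\tau)\sim1/(4\tau^2)$ such that, in the coordinates $(t,\tau)$,
\begin{gather}
Y_{\tau\tau}=B\big((t^2-4)Y_{tt}+tY_t-Y\big),\label{E:wave}\\
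(GY^2)_\tau=-B(t^2-4)(Y^2)_t .\label{E:flux}
\end{gather}
Moreover, for some $Q\in\mathcal R$,
\begin{equation}\label{E:inf}
Q-\kappa\sigma G+\kappa^2\sigma^2/(2Y^2)=O(x^{-m}).
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: $S$ is a pullback.} For small $\tau\ne0$, the zeros of $a_1$ on $X$ are simple and lie over the roots of $\Pi_1$. By Proposition \ref{P:int}(1), the residues of $u_1dx$ equal their limits, which are given by the Local Model Lemma. So $u_1dx=\kappa(U_{\nu_1-1}/U_{\nu_1})(t)\,dt$. In Proposition \ref{P:int}(2), only powers of $H_1^{-2/\nu_1}$ occur, and these are series in $t^{-2}$. Hence
\begin{equation}\label{E:pull}
S=\tilde\sigma(Z)Z_x+O(x^{-m-1}),
\end{equation}
where $\tilde\sigma$ is a series in $1/Z$ with constant coefficients. By \eqref{E:geo}, there is $Q\in\mathcal R$ with $Q_w=D^2w$ and
\begin{equation}\label{E:Q}
Q=vS-fS^2/2+\tilde\sigma(Z)\dot Z+O(x^{-m}).
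\end{equation}

\emph{Step 2: a linear equation.} In this step and the next, let $G=DZ$ and $Y=1/Z_w$. Define two elements of $\mathcal R$ by
\[\delta=G^2-2QZ_w^2,\qquad\beta=Q_wZ_w+2(QZ_w)_w-2\eta G-DG .\]
By \eqref{E:pull} and \eqref{E:Q}, we have $\delta=(\partial Z)^2+O(Z^2)=O(Z^2)$.

In the coordinates $(Z,\tau)$, we have $\partial_\tau=D-GY\partial_w$ and $w_\tau=Dw-GY$. Differentiate again, using $D^2w=Q_w$ and $DY=\eta Y-G_wY^2$. This gives
\begin{equation}\label{E:lin}
w_{\tau\tau}=(\delta Y)_Z+\beta Y .
\end{equation}
In particular, $\beta=O(Z)$ at infinity. Expanding $Y\,D^2w=Q_Z$ with $D=\partial_\tau+G\partial_Z$ gives $Yw_{\tau\tau}+(GY^2)_\tau+(\delta Y^2)_Z/2=0$. Combined with \eqref{E:lin}, this is
\begin{equation}\label{E:lin2}
(GY^2)_\tau=-\delta(Y^2)_Z-(\beta+3\delta_Z/2)Y^2 .
\end{equation}

\emph{Step 3: the coefficients.} Put $\cL=\delta\partial_Z^2-\beta\partial_Z$. For a constant polynomial $\Pi$, integration by parts in \eqref{E:lin} gives
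\[\nabla^2[\Pi(Z)\omega]=[(\cL\Pi)\omega].\]
Hence $\cL\Pi_i=-V_i\Pi_i$, since both sides have degree at most $e_i$ in $x$. These two linear equations determine $\delta$ and $\beta$, because $\Pi_1$ and $\Pi_2$ have different positive degrees. So $\delta$ and $\beta$ are rational functions of $Z$. Being polynomials in $x$, they are polynomials in $Z$, of degrees at most two and one.

Some period of $H_i\omega$ has order exactly $\tau^{-\nu_i/2}$. So $V_i\sim-\nu_i(\nu_i+2)/(4\tau^2)$, and therefore $4\tau^2\cL\to\cL_0$.

Suppose that $\Pi(Z)$ has degree less than $m$ in $x$. By \eqref{E:pull}, $\xi(\Pi(Z))$ is constant. Since $\xi$ is flat, $\xi(\cL\Pi)=0$. In the limit, $\xi(\cL_0\Pi)=0$. Thus $\xi$ kills the nonconstant $U_j$ that are among these polynomials, and it agrees on these polynomials with integration against $\varrho$. So we may take $\tilde\sigma(Z)dZ=\kappa\sigma(t)dt$.

Choose $B$ so that the coefficient of $\partial_Z$ in $\cL-B\cL_0$ does not depend on $Z$. Taking $\Pi=Z$ shows that this coefficient vanishes. Taking $\Pi=Z^2,Z^3,Z^4$, which is allowed since $4rk<m$, shows that the coefficient of $\partial_Z^2$ is $\varrho$-orthogonal to $1,Z,Z^2$. It has degree at most two, so it also vanishes. Hence $\cL=B\cL_0$, with $B=-V_1/(\nu_1(\nu_1+2))$.

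\emph{Step 4: the coordinate $t$.} If $r=2$, then $Z$ has one critical point near $P$, and the critical value $Z_c(\tau)$ tends to zero. The definition of $\delta$ gives $\dot Z_c^2=4BZ_c(Z_c-4)$. If $Z_c$ had finite order $j>0$, the two sides would have orders $2j-2$ and $j-2$. So $Z_c\equiv0$, and $\lambda t$ is a holomorphic coordinate. For $r=1$ this is already known.

The derivation of \eqref{E:lin} and \eqref{E:lin2} applies equally with $t$ in place of $Z$. Then $\delta=B(t^2-4)$ and $\beta=-3Bt$, which gives \eqref{E:wave} and \eqref{E:flux}. Finally, substituting \eqref{E:pull} in \eqref{E:Q}, and using $v-fS=O(1)$, gives \eqref{E:inf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
Put $b=\lambda t$. Near each $P$, expand $Y=\lambda\,\partial w/\partial b$ as $\sum\gamma_j(\tau)T_j(t)$. The quotient $\gamma_j/\lambda^{j+1}$ is holomorphic in $\tau$. For $j\ge1$, its value at $0$ is the $j$th Taylor coefficient of $\partial w/\partial b$ on $X_0$. By \eqref{E:wave},
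\[\ddot\gamma_j=(j^2-1)B\gamma_j ,\]
which has exponents $(1\pm j)/2$ at $\tau=0$. So $\gamma_j$ vanishes identically whenever that Taylor coefficient vanishes.

On $X_0$, the function $\Phi=(db/dw)^2$ is a rational function of $x$ with no finite poles. It is a polynomial of degree $m+2k$, and it equals one at each $P$. Let $i$ be the least order of vanishing of $\Phi-1$ at a point $P$. Then $\gamma_j\equiv0$ for $0<j<i$ at every $P$, and $\gamma_i$ has order exactly $\lambda^{i+1}$ at some point $P_0$. We will show that $(i-2)k\ge m$.

We have $G=(Db)/\lambda-t/2\tau$, so $GY^2\to\kappa t/2$ as $\tau\to0$. Put $J=G-\kappa t/(2Y^2)$. Integrating \eqref{E:flux} from $\tau=0$ and using $T_j'=jU_{j-1}$, we get
\begin{equation}\label{E:J}
J=\lambda^{-2}(t^2-4)\Big(\sum_{i\le j<2i}C_j\lambda^jU_{j-1}(t)+O(\lambda^{2i})\Big)
\end{equation}
for bounded $t$. The $C_j$ are bounded, and $C_i$ has a nonzero limit at $P_0$.

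The left side of \eqref{E:inf} is a holomorphic function of $x$ outside the cuts $t\in[-2,2]$, which lie near the points $P$. Since $\sigma^2=t\sigma-1$, it equals $-\kappa\sigma J$ plus a holomorphic function near each cut. Let $p$ be a constant polynomial in $x$ of degree less than $m$. Multiplying \eqref{E:inf} by $dp$ and integrating around the cuts gives
\begin{equation}\label{E:test}
\sum_P\int J\,p_t\,d\varrho=0 .
\end{equation}

Put $l=i-2$ if $i\ge3$, and $l=i$ otherwise. Choose $p$ so that, on $X_0$, the form $dp$ vanishes to order exactly $l-1$ at $P_0$ and its conjugate, and to order at least $l$ at the other points $P$. If $P_0$ is a Weierstrass point, then $i$ and $l$ are even, so this is consistent with parity. We can take $\deg p\le lk$.

Suppose that $lk<m$, so that \eqref{E:test} applies. Near $P$, write $p=\sum p_n(\tau)\lambda^nt^n$. The integral
\[\int(t^2-4)U_{j-1}\,t^{n-1}d\varrho\]
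vanishes for $n<j-2$. For $(j,n)=(i,l)$, it equals $1$, $-2$ or $-3$ according as $i\ge3$, $i=2$ or $i=1$. The coefficients $p_n$ with $0<n<l$ are $O(\lambda^2)$. They contribute nothing to the terms of the sum in \eqref{E:J} if $i\ge3$, and they contribute $o(\lambda^{i+l-2})$ if $i=2$. The error term in \eqref{E:J} contributes $O(\lambda^{2i-1})$.

So the only contributions of order $\lambda^{i+l-2}$ come from $(j,n)=(i,l)$ at $P_0$ and its conjugate. These are nonzero, and they are equal by symmetry. All other contributions are smaller. This contradicts \eqref{E:test}. Hence $lk\ge m>4k$, so $l=i-2$, as claimed.

The function $\Phi-1$ has $2(m+2k)$ zeros on the affine curve $X_0$, and it vanishes to order at least $i\ge m/k+2$ at each of the $2k$ points $P$. So $i=m/k+2$, and there are no other zeros. Put $N=i$, which is at least seven. Comparing divisors shows that $\Phi=1+cb^N$ with $c\ne0$. That is,
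\[\omega^2=\frac{db^2}{1+cb^N}.\]
If $N$ is odd, then $b^N$ and $b^2$ are polynomials in $x$, and hence so is $b$. In this case $(b,b_w)$ is a translation cover of a rescaled $R_N$. If $N$ is even, then $(b^2,bb_w)$ is such a cover.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{M2}]
If the trace field has degree at least three, apply Theorem \ref{T:two} to two conjugates of $L$.

Now consider a Teichm\"uller curve in $\hyp(4)$ with quadratic trace field. Here $m=5$. The conjugate of $L$ and the complement in (B1) both have rank two, so their degrees are $1$ and $2$ in some order. Let $\chi_e$ belong to the one of degree $e$. Neither function vanishes identically. Otherwise the line bundle spanned by $a\omega$ would be flat and unitary, hence of degree zero, whereas its degree is $(1-2e/m)\deg L^{1,0}>0$. So both substructures are admissible.

For $e=1$ we have $u\,dx=dH_1/H_1$. By Proposition \ref{P:int}(2), the moments $\xi(H_1^j)$ are constant for $j\le4$. Since $a_2$ is monic and $\xi$-orthogonal to $1$ and $x$, the quotient $a_2/\chi_1$ is a polynomial in $H_1$ with constant coefficients. So $\chi_2$ is a nonzero constant times $\chi_1^2$. One of the two functions is nonzero at the cusps, hence both are, and Theorem \ref{T:two} applies.

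Finally, suppose that a surface in $\hyp(4)$ covers $R_N$ with $N\ge7$. The genus of $R_N$ is at least two. The invariant $m$ of $R_N$, which is $N-2$ for $N$ odd and $N/2-1$ for $N$ even, must divide $5$. So $N$ is $7$ or $12$, and the cover has degree one.
\end{proof}

\end{document}
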